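\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\PP}{\mathcal{P}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\db}{\bar\partial}
\newcommand{\ddb}{\mathrm{i}\partial\bar\partial}
\newcommand{\one}{\mathbf{1}}

\title{A B\'ekoll\'e--Bonami Theorem for Gromov Hyperbolic Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We characterize the weights for which the Bergman projection is bounded on weighted $L^p$, on every Gromov hyperbolic domain with bounded intrinsic geometry. The condition is a test on reproducing kernels. No boundary regularity and no kernel estimates are assumed. The main tool is a new analogue for the Bergman kernel of Ancona's inequality for Green functions.
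\end{abstract}

\section{Introduction}

B\'ekoll\'e and Bonami \cite{BB,Bek} found the weights $\sigma$ for which the Bergman projection $\PP$ of the unit ball $\BB\subset\mathbb{C}^n$ is bounded on $L^p_\sigma$. They are the weights that satisfy the $\mathcal{B}_p$ condition
$$\sup_T\left(\frac1{\mu(T)}\int_T\sigma\,d\mu\right)\left(\frac1{\mu(T)}\int_T\sigma^{-1/(p-1)}\,d\mu\right)^{p-1}<\infty,$$
where $\mu$ is Lebesgue measure and $T$ runs over the non-isotropic balls that touch the boundary.

Huo, Wagner and Wick \cite{HWW} proved that the analogous condition is sufficient on McNeal's simple domains. They proved necessity on strongly pseudoconvex domains, and on the other simple domains under additional hypotheses, including a pointwise lower bound for the kernel. They observed that larger classes of domains would probably require new kernel estimates or the method of \cite{LS}. Other work gives sharp constants \cite{HWW2,GHK}, and treats strongly pseudoconvex domains of limited smoothness \cite{WW} and simply connected planar domains \cite{GW}. Each of these results starts from explicit estimates or formulas, either for the kernel or for an operator that approximates $\PP$.

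We show that such information is not needed. The full theorem, with both necessity and sufficiency, follows from intrinsic properties of the domain.

\begin{definition}
A pseudoconvex domain $\Omega\subset\mathbb{C}^n$ is \emph{admissible} if it has a smooth Hermitian metric $g$, with distance $d$, such that the following hold for some $A\geq1$.
\begin{enumerate}
\item[(G1)] For each $z\in\Omega$ there is an injective holomorphic map $\Psi_z:\BB\to\Omega$ with $\Psi_z(0)=z$ and $A^{-1}|v|\leq|\Psi_z'(\zeta)v|_g\leq A|v|$ for all $\zeta\in\BB$ and $v\in\mathbb{C}^n$.
\item[(G2)] There is a real function $\lambda\in C^2(\Omega)$ with $\ddb\lambda\geq g$ and $|d\lambda|_g\leq A$.
\item[(G3)] The space $(\Omega,d)$ is Gromov hyperbolic.
\end{enumerate}
\end{definition}

Zimmer \cite{Z21} showed that his domains with \emph{bounded intrinsic geometry}, which include the uniformly squeezing domains, satisfy (G1) and (G2) for the Bergman metric. He also showed that on these domains the Bergman and Kobayashi metrics are comparable. Hence the following domains, and all their biholomorphic images, are admissible:
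\begin{enumerate}
\item smoothly bounded domains that are strongly pseudoconvex \cite{BaBo}, convex of finite type \cite{Z16}, or pseudoconvex of finite type in $\mathbb{C}^2$ \cite{Fi};
\item convex and $\mathbb{C}$-convex domains without complex lines whose Kobayashi distance is Gromov hyperbolic, whatever their boundary regularity (see \cite{Z17} for non-smooth examples);
\item simply connected domains with a complete K\"ahler metric of pinched negative curvature.
\end{enumerate}

Let $K(z,w)$ be the Bergman kernel. We write
$$K(z)=K(z,z),\qquad K_w=K(\cdot,w),\qquad k_w=K(w)^{-1/2}K_w,\qquad d\nu=K(z)\,d\mu(z),$$
and we let $\PP^+$ be the operator with kernel $|K(z,w)|$. A \emph{weight} is a measurable function $\sigma$ with $0<\sigma<\infty$ almost everywhere. Put $p'=p/(p-1)$ and $\sigma'=\sigma^{-1/(p-1)}$. We call $\PP$ bounded on $L^p_\sigma$ if $\|\PP f\|_{L^p_\sigma}\leq C\|f\|_{L^p_\sigma}$ for all $f\in L^2\cap L^p_\sigma$.

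\begin{definition}
For $1<p<\infty$, a weight $\sigma$ belongs to the class $\KK_p$ if
$$[\sigma]_{\KK_p}:=\sup_{z\in\Omega}\|k_z\|_{L^p_\sigma}\|k_z\|_{L^{p'}_{\sigma'}}<\infty .$$
\end{definition}

In other words, the rank one projections onto the individual kernels are uniformly bounded on $L^p_\sigma$. The main result is that this test decides the matter.

\begin{theorem}\label{main}
Let $\Omega$ be admissible, let $1<p<\infty$, and let $\sigma$ be a weight. The following are equivalent:
\begin{enumerate}[\upshape(i)]
\item $\PP$ is bounded on $L^p_\sigma(\Omega)$;
\item $\PP^+$ is bounded on $L^p_\sigma(\Omega)$;
\item $\sigma\in\KK_p$.
\end{enumerate}
\end{theorem}

In this generality $\PP$ is not a Calder\'on--Zygmund operator, and even the constant weight can fail the test. The usual size estimate is replaced by an inequality that compares the kernel with itself. For $N>0$ put
$$\Phi_m(x)=\int_\Omega e^{-Nd(m,w)}|k_w(x)|\,d\nu(w).$$
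For large $N$, this is essentially an average of $|k_w(x)|$ over the points $w$ near $m$.

\begin{theorem}\label{ancona}
Let $\Omega$ be admissible. For every $N>0$ there is a constant $C_N$ such that, whenever $m$ lies on a minimizing geodesic from $x$ to $y$,
$$|K(x,y)|\leq C_N\,\Phi_m(x)\,\Phi_m(y).$$
\end{theorem}

The model is Ancona's inequality $G(x,y)\leq C\,G(x,m)G(m,y)$ for Green functions in negative curvature \cite{An}. Its proof rests on positivity and the maximum principle. The Bergman kernel is complex valued and may vanish, so we argue by holomorphic approximation. Theorem \ref{ancona} also differs from the known Agmon-type bounds $|\langle k_x,k_y\rangle|\leq Ce^{-cd(x,y)}$ (see \cite{BDS}), which lose in the exponent and therefore cannot identify the exact class of weights.

We record two consequences. The first concerns the unweighted problem.

\begin{corollary}\label{range}
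Let $\Omega$ be admissible. Then $\PP^+$ is bounded on $L^2(\Omega)$. The set of $p\in(1,\infty)$ for which $\PP$ is bounded on $L^p(\Omega)$ is an open interval containing $2$ if
\begin{equation}\label{harnack}
\sup\{K(z)/K(w):d(z,w)\leq1\}<\infty,
\end{equation}
and it equals $\{2\}$ otherwise.
\end{corollary}

The second removes the additional hypotheses from the necessity theorem of \cite{HWW} for two of the classes considered there.

\begin{corollary}\label{simple}
Let $\Omega$ be smoothly bounded, and either convex of finite type or pseudoconvex of finite type in $\mathbb{C}^2$. For $1<p<\infty$, the projection $\PP$ is bounded on $L^p_\sigma(\Omega)$ if and only if $\sigma$ belongs to the class $\mathcal{B}_p$ of \cite{HWW}.
\end{corollary}

Throughout, $c$ and $C$ are positive constants that may change from line to line. They never depend on the points or functions involved. We write $a\lesssim b$ for $a\leq Cb$, and $a\approx b$ for $a\lesssim b\lesssim a$. The symbol $\|\cdot\|$ is the norm of $L^2(\Omega,\mu)$, with the pointwise length of a form measured by $g$. The Bergman space is $A^2(\Omega)$, and $B(z,r)$ is the open ball for $d$.

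\section{Background and Definitions}

From now on $\Omega$ is admissible. Hyperbolicity is not used in this section. By (G1),
\begin{equation}\label{balls}
B(z,s/A)\subset\Psi_z(s\BB)\subset B(z,As),\qquad 0<s\leq1.
\end{equation}
Thus $g$ is complete and small balls of equal radius have comparable volume. Consequently a ball of radius $r$ contains at most $C_se^{Cr}$ points of an $s$-separated set.

Transplanting a fixed bump function by the charts gives a partition of unity $\{\theta_j\}$ with bounded overlap, with $\theta_j$ supported in a ball $B(z_j,1/2)$ and $|d\theta_j|_g+|\partial\db\theta_j|_g\lesssim1$. The \emph{smoothing} of a real function $f$ is $\tilde f=\sum f(z_j)\theta_j$. Its value at $z$ is a convex combination of values of $f$ on $B(z,1)$, and
\begin{equation}\label{smoothing}
|d\tilde f(z)|_g+|\partial\db\tilde f(z)|_g\lesssim\operatorname*{osc}_{B(z,1)}f .
\end{equation}

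We use three known results. The first is the Donnelly--Fefferman estimate \cite{DF,Ber}, applied to a small multiple of $\lambda$. The second is due to B\l ocki \cite{Bl93}. The third is a form of \cite[Theorem 4.4.5]{Ho}.

\begin{proposition}\label{known}
\begin{enumerate}[\upshape(a)]
\item If $\psi$ is plurisubharmonic on $\Omega$ and $\alpha$ is a $\db$-closed $(0,1)$-form, then $\db u=\alpha$ has a solution with
$$\int_\Omega|u|^2e^{-\psi}\,d\mu\leq C\int_\Omega|\alpha|_g^2e^{-\psi}\,d\mu,$$
provided the right side is finite. The constant does not depend on $\psi$.
\item Let $h,v\leq0$ be bounded plurisubharmonic functions on a bounded domain, with $h\to0$ at the boundary. Then
$$\int|h|^n(\ddb v)^n\leq n!\,\|v\|_\infty^{n-1}\int|v|(\ddb h)^n.$$
\item There is $c_n>0$ such that every negative plurisubharmonic function $\phi$ on $\BB$ with $\int_\BB|\phi|\,d\mu\leq c_n$ satisfies $\int_{\frac12\BB}e^{-\phi}\,d\mu\lesssim1$.
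\end{enumerate}
\end{proposition}

\begin{lemma}\label{uv}
For each $z\in\Omega$ there is a positive $C^2$ function $u_z$ such that $u_z(z)\approx1$, $|d\log u_z|_g\lesssim1$, and
$$\ddb(-u_z)\geq c\,u_z\,g,\qquad u_z(w)u_w(z)\lesssim e^{-cd(z,w)}.$$
There is also a negative plurisubharmonic function $v_z$ with $|v_z|\leq\min(u_z,C)$ that equals $-u_z$ on $\Psi_z(\BB)$.
\end{lemma}

\begin{proof}
Let $\rho_z$ be the smoothing of $d(\cdot,z)$. Put $\eta=\epsilon(\lambda-\lambda(z))+\epsilon^2\rho_z$ and $u_z=e^{-\eta}$. Then
$$\ddb(-u_z)=u_z\left(\ddb\eta-\mathrm{i}\partial\eta\wedge\db\eta\right)\geq(\epsilon-C\epsilon^2)u_z\,g,$$
and we fix a small $\epsilon>0$. The terms involving $\lambda$ cancel in $u_z(w)u_w(z)$. Finally take $v_z=\max(-u_z,-C)$, where $C$ is a uniform bound for $u_z$ on $B(z,A)$.
\end{proof}

The following local estimates are essentially in \cite{Z21}. Write $J_z=\det\Psi_z'$.

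\begin{lemma}\label{local}
\begin{enumerate}[\upshape(a)]
\item We have $K(\Psi_z(\zeta))|J_z(\zeta)|^2\approx1$ for $|\zeta|\leq1/2$. In particular, $\nu$ is comparable to the volume measure of $g$.
\item If $0<r\leq1$ and $F$ is holomorphic on $B(z,r)$, then
$$\frac{|F(z)|}{K(z)^{1/2}}\leq C_r\int_{B(z,r)}\frac{|F|}{K^{1/2}}\,d\nu\leq C_r'\|F\|_{L^2(B(z,r))}.$$
\item There are $r_0\in(0,\frac1{2A})$ and unimodular functions $\omega_z$ such that, for $x,y\in B(z,r_0)$,
$$\operatorname{Re}\left(\omega_z(x)K(x,y)\overline{\omega_z(y)}\right)\geq\tfrac12K(x)^{1/2}K(y)^{1/2}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
The upper bound in (a) is the mean value inequality for $(F\circ\Psi_z)J_z$. For the lower bound, identify $\BB$ with its image and fix $|\zeta_0|\leq1/2$. Take $\chi\in C_c^\infty(\BB)$ with $0\leq\chi\leq1$ and $\chi=1$ on $\frac34\BB$. For large $C$, the function $\psi=2n\chi\log|\zeta-\zeta_0|+Cv_z$ is plurisubharmonic on $\Omega$. It is uniformly bounded above, and uniformly bounded on the support of $\db\chi$. Solve $\db u=\db(\chi/J_z)$ by Proposition \ref{known}(a). Since $e^{-\psi}$ is not integrable at $\zeta_0$, we have $u(\zeta_0)=0$. So $\chi/J_z-u$ is holomorphic, has norm $\lesssim1$, and equals $1/J_z(\zeta_0)$ at $\zeta_0$. This proves (a).

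Part (b) follows from (a) and the mean value inequality. For (c), the function $K(\Psi_z(\zeta),\Psi_z(\xi))J_z(\zeta)\overline{J_z(\xi)}$ is uniformly bounded for $|\zeta|,|\xi|\leq1/2$ and is $\approx1$ at the origin. By the Cauchy estimates it is uniformly Lipschitz near the origin. We may therefore take $\omega_z=(J_z/|J_z|)\circ\Psi_z^{-1}$.
\end{proof}

The next estimate is a standard consequence of a spectral gap. We prove it by the method of Combes and Thomas \cite{CT}.

\begin{lemma}\label{decay}
Let $W,W'\subset\Omega$ be measurable sets with $d(W,W')\geq R$.
\begin{enumerate}[\upshape(a)]
\item If $f$ vanishes off $W'$, then $\|\one_W\PP f\|\lesssim e^{-cR}\|f\|$.
\item If $h\in L^2$ and $\db h$ vanishes off $W'$, then $\|\one_W(I-\PP)h\|\lesssim e^{-cR}\|\db h\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Proposition \ref{known}(a) with $\psi=0$ gives
\begin{equation}\label{gap}
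\|(I-\PP)h\|\lesssim\|\db h\|,\qquad h\in L^2.
\end{equation}
Consider the self-adjoint operator $\mathcal D(h,\alpha)=(\db^*\alpha,\db h)$ on pairs consisting of a function and a $(0,1)$-form. By \eqref{gap}, its spectrum lies in $\{0\}\cup\{|t|\geq2\kappa\}$ for some $\kappa>0$.

Let $b=c\min(d(\cdot,W'),R)$. Multiplication by $e^{\pm b}$ preserves the domain of $\mathcal D$, and $e^b\mathcal De^{-b}-\mathcal D$ has norm at most $\kappa/2$ if $c$ is small. Hence $\|e^b(t-\mathcal D)^{-1}e^{-b}\|\leq2/\kappa$ on the circle $|t|=\kappa$. The spectral theorem gives
\begin{align*}
(\PP f,0)&=\frac1{2\pi\mathrm i}\oint_{|t|=\kappa}(t-\mathcal D)^{-1}(f,0)\,dt,\\
((I-\PP)h,0)&=-\frac1{2\pi\mathrm i}\oint_{|t|=\kappa}(t-\mathcal D)^{-1}(0,\db h)\,\frac{dt}t .
\end{align*}
Both assertions follow, since $b=0$ on $W'$ and $b=cR$ on $W$.
\end{proof}

The function $u_m$ may grow in some directions. We need a replacement that decays in every direction, at least on average. The idea of exchanging two points by means of Proposition \ref{known}(b) comes from work of Herbort \cite{He} and B\l ocki \cite{Bl05} on the pluricomplex Green function.

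\begin{lemma}\label{centered}
Fix $\varepsilon>0$. For each $m\in\Omega$ there is a negative plurisubharmonic function $\phi_m$ on $\Omega$ such that
$$\ddb\phi_m\geq e^{-\varepsilon d(\cdot,m)}g,\qquad\int_\BB|\phi_m\circ\Psi_z|\,d\mu\lesssim e^{-cd(z,m)}\quad(z\in\Omega).$$
The constants may depend on $\varepsilon$.
\end{lemma}

\begin{proof}
Exhaust $\Omega$ by increasing bounded hyperconvex domains $\Omega_j\supset\Psi_m(\frac34\overline\BB)$. Let $h_j$ be the regularized relative extremal function of $Y=\Psi_m(\frac12\overline\BB)$ in $\Omega_j$ (see \cite{Kl}). Then $-1\leq h_j<0$, and $h_j=-1$ in the interior of $Y$. Moreover $h_j\to0$ at $b\Omega_j$, and $(\ddb h_j)^n$ is supported in $Y$. The total mass of this measure is $\lesssim1$, by the Chern--Levine--Nirenberg inequality in the chart $\Psi_m$.

The $h_j$ decrease to a negative plurisubharmonic function $h$. Put $I(z)=\int_\BB|h\circ\Psi_z|\,d\mu$. Since $Cv_m\leq-1$ on $Y$, we have $h\geq Cv_m$, and so $I(z)\lesssim u_m(z)$. On the other hand, Proposition \ref{known}(b) gives
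$$\int_{\Omega_j}|h_j|^n(\ddb v_z)^n\lesssim\sup_Y|v_z|\lesssim u_z(m).$$
As $\ddb v_z\gtrsim g$ on $\Psi_z(\BB)$, letting $j\to\infty$ yields $I(z)^n\lesssim u_z(m)$. Multiplying the two bounds, we obtain
$$I(z)^{n+1}\lesssim u_m(z)u_z(m)\lesssim e^{-cd(z,m)}.$$

We also need a lower bound for $|h|$. Let $r=1/(4A)$, so that $|h|=1$ on $B(m,r)$. If $d(z,w)<2r$, then $B(z,r)\subset\Psi_w(\frac34\BB)$. Since $|h|\circ\Psi_w$ is positive and superharmonic, it follows that $|h(w)|\geq c\inf_{B(z,r)}|h|$. Iterating along a geodesic gives $|h|\gtrsim e^{-Cd(\cdot,m)}$.

Now set $\phi=-|h|^su_m^t$, where $s,t>0$ and $s+t\leq1$. The function $(a,b)\mapsto-(-a)^s(-b)^t$ is convex and increasing in each variable for $a,b<0$. The chain rule, after a local regularization of $h$, gives
$$\ddb\phi\geq t|h|^su_m^{t-1}\,\ddb(-u_m)\geq ct|\phi|\,g\gtrsim te^{-C(s+t)d(\cdot,m)}g.$$
By H\"older's inequality, $\int_\BB|\phi\circ\Psi_z|\,d\mu\lesssim e^{-(cs-Ct)d(z,m)}$. Choose $s$ small in terms of $\varepsilon$, then $t$ small in terms of $s$, and let $\phi_m$ be a large multiple of $\phi$.
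\end{proof}

\section{An Ancona Inequality for the Bergman Kernel}

All geodesics below are minimizing, and $[x,y]$ denotes one from $x$ to $y$. Write $(z|w)_m=\frac12(d(z,m)+d(w,m)-d(z,w))$. Condition (G3) means that for some $\delta\geq0$,
$$(z|w)_m\geq\min\{(z|v)_m,(v|w)_m\}-\delta\qquad\text{for all }z,w,v,m.$$
After enlarging $\delta$, we may use the following standard facts (see \cite{BH,Va}).
\begin{itemize}
\item Each side of a geodesic triangle lies within $\delta$ of the union of the other two.
\item We have $(z|w)_m\leq d(m,[z,w])\leq(z|w)_m+2\delta$.
\item There is $\varepsilon>0$, with $\varepsilon\delta\leq1/5$, such that for each $m$ some symmetric function $\varrho_m$ on $\Omega\times\Omega$ satisfies the triangle inequality and
$$\tfrac12e^{-\varepsilon(z|w)_m}\leq\varrho_m(z,w)\leq e^{-\varepsilon(z|w)_m}.$$
\end{itemize}
We use Lemma \ref{centered} with this $\varepsilon$, and we put $\Delta=1+\varepsilon^{-1}\log6$.

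Fix $x,y\in\Omega$ and a unit speed geodesic $\gamma:[0,D]\to\Omega$ from $x$ to $y$. The function $\tau(z)=(z|y)_x$ is $1$-Lipschitz, takes values in $[0,D]$, and satisfies $\tau(\gamma(t))=t$. Exchanging $x$ and $y$ replaces $\tau$ by $D-\tau$. Define half-spaces and cutoffs by
$$U_t=\{\tau<t\},\qquad\chi_t=\min\{1,(t+1-\tau)_+\}.$$
Thus $\chi_t=1$ on $U_t$, $\chi_t=0$ off $U_{t+1}$, and $|\db\chi_t|_g\lesssim1$.

\begin{lemma}\label{geometry}
Let $0\leq t\leq D$ and $m=\gamma(t)$.
\begin{enumerate}[\upshape(a)]
\item If $\tau(z)<t-2\delta$ and $\tau(w)\geq t$, then $d(z,w)\geq d(w,m)-4\delta$.
\item There is a smooth $\beta:\Omega\to[0,1]$ with $\beta=0$ on $U_{t-\Delta}$, $\beta=1$ off $U_{t+1}$, and $|\partial\db\beta|_g\lesssim e^{-\varepsilon d(\cdot,m)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Direct computation gives $(z|x)_m-(z|y)_m=t-\tau(z)$. Both products are nonnegative, and the smaller is at most $\delta$ because $(x|y)_m=0$. Hence
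\begin{equation}\label{product}
(t-\tau(z))_+\leq(z|x)_m\leq(t-\tau(z))_++\delta .
\end{equation}
In (a) we therefore have $(z|x)_m>2\delta$ and $(w|x)_m\leq\delta$. This forces $(z|w)_m\leq2\delta$, which gives the assertion.

For (b), \eqref{product} shows that $\varrho_m(z,x)\leq1/6$ when $\tau(z)\leq t-\Delta+1$, and that $\varrho_m(z,x)\geq1/3$ when $\tau(z)\geq t$. If $d(z,w)\leq1$, then
$$|\varrho_m(z,x)-\varrho_m(w,x)|\leq\varrho_m(z,w)\lesssim e^{-\varepsilon d(z,m)}.$$
By \eqref{smoothing}, we may take $\beta$ to be the smoothing of $\min\{1,(6\varrho_m(\cdot,x)-1)_+\}$.
\end{proof}

The key step is a Runge theorem for half-spaces in which the error is smaller than any exponential.

\begin{lemma}\label{runge}
Let $s\geq0$ and $L\geq\Delta+4$. If $h\in L^2(\Omega)$ is holomorphic on $U_{s+L}$, then there is $H\in A^2(\Omega)$ with
$$\|H\|\lesssim\|h\|,\qquad\|h-H\|_{L^2(U_s)}\lesssim\exp(-ce^{cL})\|h\|.$$
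The constants do not depend on $s$ or $L$.
\end{lemma}

\begin{proof}
If $s+L>D$, then $U_{s+L}=\Omega$ and we take $H=h$. Otherwise let $t=s+\Delta$, and take $m$ and $\beta$ from Lemma \ref{geometry}. By Lemma \ref{centered}, there is a constant $C_0$ such that
$$\psi=M(\beta+C_0\phi_m)$$
is plurisubharmonic for every $M>0$. We have $\psi\leq M$ on $\Omega$ and $\psi\leq0$ on $U_s$.

Let $\chi=\chi_{s+L-3}$. The form $\db\chi$ is supported in $Z=\{s+L-3\leq\tau\leq s+L-2\}$. On $Z$ we have $\beta=1$ and $d(\cdot,m)\geq L-3-\Delta$. So we can choose $M=ce^{cL}$, with $c$ small, in such a way that
$$\int_\BB|C_0M\phi_m\circ\Psi_z|\,d\mu\leq c_n\qquad\text{for all }z\in Z.$$
Proposition \ref{known}(c) then gives $\int_{B(z,r_0)}e^{-C_0M\phi_m}\,d\nu\lesssim1$ for $z\in Z$. Since $B(z,2)\subset U_{s+L}$, Lemma \ref{local}(b) gives $|h|^2/K\lesssim\|h\|^2_{L^2(B(z,2))}$ on $B(z,r_0)$. Summing over a maximal $r_0$-separated subset of $Z$, we obtain
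$$\int_\Omega|h\,\db\chi|_g^2\,e^{-\psi}\,d\mu\lesssim e^{-M}\|h\|^2.$$
Solve $\db u=h\,\db\chi$ by Proposition \ref{known}(a). The two upper bounds for $\psi$ give $\|u\|^2\lesssim\|h\|^2$ and $\|u\|_{L^2(U_s)}^2\lesssim e^{-M}\|h\|^2$. Take $H=\chi h-u$.
\end{proof}

Fix $N>0$. In the rest of this section the constants may depend on $N$. For $t\geq0$ put
$$E_x(t)=\|K_x\|_{L^2(\Omega\setminus U_t)},\qquad E_x^*(t)=\sup_{0\leq s\leq t}e^{-N(t-s)}E_x(s).$$
Note that $E_x(0)=K(x)^{1/2}$, and that $E^*_x(s)\leq e^{N(t-s)}E_x^*(t)$ for $s\leq t$.

\begin{lemma}\label{pointwise}
If $t\geq1$ and $h\in L^2(\Omega)$ is holomorphic on $U_t$, then
$$|(I-\PP)h(x)|\lesssim E_x^*(t)\|h\|.$$
\end{lemma}

\begin{proof}
Let $Q(t)$ be the supremum of the left side over all such $h$ with $\|h\|\leq1$. Since $B(x,1)\subset U_t$, Lemma \ref{local}(b) gives $Q(t)\lesssim K(x)^{1/2}$.

Fix $L$ so large that the error in Lemma \ref{runge} is at most $\frac12e^{-NL}\|h\|$. Let $s\geq1$, let $h$ be holomorphic on $U_{s+L}$, and take $H$ from that lemma. With $f=h-H$,
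$$(I-\PP)h(x)=(I-\PP)f(x)=(I-\PP)(\one_{U_s}f)(x)-\langle\one_{\Omega\setminus U_s}f,K_x\rangle.$$
Therefore
$$Q(s+L)\leq\tfrac12e^{-NL}Q(s)+CE_x(s).$$
The ratio $q=Q/E_x^*$ is uniformly bounded on $[1,1+L]$ and satisfies $q(s+L)\leq\frac12q(s)+Ce^{NL}$. So it is uniformly bounded on $[1,\infty)$.
\end{proof}

Next we show that the whole tail of $K_x$ is controlled by its values near the geodesic.

\begin{lemma}\label{tail}
For $0\leq t\leq D$ we have $E_x^*(t)\lesssim\Phi_{\gamma(t)}(x)$.
\end{lemma}

\begin{proof}
Let $R>4\delta+1$, and put $\ell(s)=\|K_x\|_{L^2(B(\gamma(s),R))}$. Suppose first that $2\delta+3\leq s\leq D$. Put
$$s'=s-2\delta-2,\qquad\chi=\chi_{s'},\qquad W=\Omega\setminus\big(U_s\cup B(\gamma(s),R)\big).$$
By Lemma \ref{geometry}(a), the distance from $W$ to the support of $\chi$ is at least $R-4\delta$. Let $f$ vanish off $W$, with $\|f\|=1$. Since $\chi(x)=1$ and $f\chi=0$,
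\begin{align*}
\langle f,K_x\rangle=(\chi\PP f)(x)&=(I-\PP)(\chi\PP f)(x)+\langle\PP f,\chi K_x\rangle\\
&=(I-\PP)(\chi\PP f)(x)-\langle f,(I-\PP)(\chi K_x)\rangle .
\end{align*}
The first term is $\lesssim e^{-cR}E_x^*(s')$ by Lemmas \ref{pointwise} and \ref{decay}(a). The second is $\lesssim e^{-cR}\|K_x\db\chi\|\lesssim e^{-cR}E_x(s')$ by Lemma \ref{decay}(b). These constants do not depend on $R$, so we can fix $R$ large enough that
$$E_x(s)\leq\ell(s)+\tfrac12E_x^*(s).$$

For $s\leq2\delta+3$ we simply have $E_x(s)\leq K(x)^{1/2}\lesssim\ell(0)$, by Lemma \ref{local}(b). Multiply by $e^{-N(t-s)}$, take the supremum over $s\in[0,t]$, and absorb the finite term $\frac12E_x^*(t)$. This gives
$$E_x^*(t)\lesssim\sup_{0\leq s\leq t}e^{-N(t-s)}\ell(s).$$
Since $|K_x(w)|K(w)^{-1/2}=|k_w(x)|$, Lemma \ref{local}(b) also gives
$$\ell(s)\lesssim\int_{B(\gamma(s),R+1)}|k_w(x)|\,d\nu(w).$$
On this ball $e^{-N(t-s)}\lesssim e^{-Nd(\gamma(t),w)}$, and the lemma follows.
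\end{proof}

\begin{proof}[Proof of Theorem \ref{ancona}]
By the definition of $\Phi$ and Lemma \ref{local}(b),
\begin{equation}\label{basic}
\Phi_m\leq e^{Nd(m,m')}\Phi_{m'},\qquad|k_m|\lesssim\Phi_m .
\end{equation}
In particular $|K(x,y)|=|k_x(x)||k_x(y)|\lesssim\Phi_x(x)\Phi_x(y)$. This settles the case where $m$ is within distance $2$ of $x$, and by symmetry the case where it is within distance $2$ of $y$.

Now let $m=\gamma(t)$ with $1\leq t\leq D-2$. Put $\chi=\chi_t$ and
$$h_1=(I-\PP)(\chi K_y),\qquad h_2=(I-\PP)(\chi K_x).$$
Then $h_1(x)=K(x,y)-\langle\chi K_y,K_x\rangle$ and $h_2(y)=-\langle\chi K_x,K_y\rangle$. Hence
$$K(x,y)=h_1(x)-\overline{h_2(y)}.$$
Define $E_y$ and $E_y^*$ using the reversed geodesic. By \eqref{gap}, we have $\|h_1\|\lesssim E_y(D-t-1)$ and $\|h_2\|\lesssim E_x(t)$. Both $h_1$ and $h_2$ are fixed by $I-\PP$ and are holomorphic off $\{t\leq\tau\leq t+1\}$. Apply Lemma \ref{pointwise} to $h_1$ at $x$ and to $h_2$ at $y$, and then apply Lemma \ref{tail}:
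$$|K(x,y)|\lesssim E_x^*(t)\,E_y^*(D-t-1)\lesssim\Phi_{\gamma(t)}(x)\,\Phi_{\gamma(t+1)}(y).$$
The theorem follows from \eqref{basic}.
\end{proof}

\section{The Sufficiency of the $\KK_p$ Condition}

In this section $\sigma\in\KK_p$, and the constants may depend on $p$ and $[\sigma]_{\KK_p}$. Write
$$X=L^p_\sigma,\qquad X'=L^{p'}_{\sigma'},\qquad a(z)=\|k_z\|_X,\qquad a'(z)=\|k_z\|_{X'}.$$
The hypothesis is symmetric, so each statement about $X$ and $a$ has a counterpart for $X'$ and $a'$.

If $d(z,w)<r_0$, Lemma \ref{local}(c) gives $\frac12\leq|\langle k_z,k_w\rangle|\leq a(z)a'(w)$. Thus $a(w)\leq2[\sigma]_{\KK_p}a(z)$. Iterating, we find $N_0$ such that
\begin{equation}\label{growth}
a(w)\lesssim e^{N_0d(z,w)}a(z),\qquad a'(w)\lesssim e^{N_0d(z,w)}a'(z).
\end{equation}
Let $\Lambda$ be a maximal $1$-separated subset of $\Omega$. Since balls grow at most exponentially, there is $N_1$ such that $\int e^{-N_1d(z,w)}\,d\nu(w)$ and $\sum_{m\in\Lambda}e^{-N_1d(z,m)}$ are bounded in $z$. We fix any $N\geq N_0+N_1$ in the definition of $\Phi$. Minkowski's inequality then gives
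\begin{equation}\label{norms}
\|\Phi_m\|_X\lesssim a(m),\qquad\|\Phi_m\|_{X'}\lesssim a'(m).
\end{equation}

We will improve \eqref{norms} to exponential decay away from $m$. Put
$$\Gamma(m,m')=\iint e^{-Nd(m,w)}\,|\langle k_w,k_{w'}\rangle|\,e^{-Nd(w',m')}\,d\nu(w)\,d\nu(w').$$

\begin{lemma}\label{sum}
For every $m\in\Omega$ we have $\sum_{m'\in\Lambda}\big(\Gamma(m,m')a(m')\big)^p\lesssim a(m)^p$.
\end{lemma}

\begin{proof}
Let $F$ be holomorphic and let $B=B(z,r_0)$. Since $|k_z|\geq\frac12K^{1/2}$ on $B$, Lemma \ref{local}(b) gives
$$a(z)\frac{|F(z)|}{K(z)^{1/2}}\lesssim a(z)\int_B|F||k_z|\,d\mu\leq a(z)a'(z)\|\one_BF\|_X\lesssim\|\one_BF\|_X .$$
Take $F=k_w$, raise to the power $p$, and integrate in $z$:
$$\int_\Omega\big(a(z)|\langle k_w,k_z\rangle|\big)^p\,d\nu(z)\lesssim a(w)^p.$$
By Schur's test, the kernel $e^{-N_1d(w',m')}$ maps $L^p(\nu)$ boundedly to $\ell^p(\Lambda)$. Together with \eqref{growth} and Minkowski's inequality, this bounds the $\ell^p$ norm in the statement by $C\int e^{-Nd(m,w)}a(w)\,d\nu(w)\lesssim a(m)$.
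\end{proof}

\begin{lemma}\label{factor}
If $m'$ lies within distance $1$ of a geodesic $[m,x]$, then
$$\Phi_m(x)\lesssim\Gamma(m,m')\Phi_{m'}(x).$$
\end{lemma}

\begin{proof}
For each $w$, the point $m'$ is within $\delta+1$ of $[w,x]$ or of $[m,w]$. In the first case, Theorem \ref{ancona} and \eqref{basic} give
$$|k_w(x)|\lesssim\Phi_{m'}(x)\frac{\Phi_{m'}(w)}{K(w)^{1/2}}=\Phi_{m'}(x)\int_\Omega|\langle k_w,k_{w'}\rangle|\,e^{-Nd(w',m')}\,d\nu(w').$$
In the second case, $d(m,w)\geq d(m,m')+d(m',w)-2\delta-2$. Inserting these bounds in the integral that defines $\Phi_m(x)$, we obtain
$$\Phi_m(x)\lesssim\left(\Gamma(m,m')+e^{-Nd(m,m')}\right)\Phi_{m'}(x).$$
Finally $\Gamma(m,m')\gtrsim e^{-Nd(m,m')}$, as one sees by restricting both integrals to $B(m,r_0)$.
\end{proof}

Summability and submultiplicativity together force exponential decay, as in Datko's theorem on semigroups \cite{Da}.

\begin{proposition}\label{improve}
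For $m\in\Omega$ and $r\geq0$,
$$\|\one_{\Omega\setminus B(m,r)}\Phi_m\|_X\lesssim e^{-cr}a(m),\qquad\|\one_{\Omega\setminus B(m,r)}\Phi_m\|_{X'}\lesssim e^{-cr}a'(m).$$
\end{proposition}

\begin{proof}
It is enough to treat $X$. Let
$$\Theta(r)=\sup_{m\in\Omega}a(m)^{-1}\|\one_{\Omega\setminus B(m,r)}\Phi_m\|_X,$$
which is bounded by \eqref{norms}. Fix $m$ and an integer $R\geq1$. Each point of $\Lambda$ belongs to at most three of the shells $\Lambda_j=\{m'\in\Lambda:|d(m,m')-j|\leq1\}$. By Lemma \ref{sum}, there is $j\in\{1,\dots,R\}$ with
$$\sum_{m'\in\Lambda_j}\big(\Gamma(m,m')a(m')\big)^p\lesssim R^{-1}a(m)^p.$$
If $d(m,x)\geq R+1+r$, some $m'\in\Lambda_j$ lies within $1$ of the point of $[m,x]$ at distance $j$ from $m$. For this point, $d(m',x)\geq r$. Lemma \ref{factor} therefore gives
$$\one_{\Omega\setminus B(m,R+1+r)}\Phi_m^p\lesssim\sum_{m'\in\Lambda_j}\Gamma(m,m')^p\,\one_{\Omega\setminus B(m',r)}\Phi_{m'}^p .$$
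Integrating against $\sigma$, we get $\Theta(R+1+r)\leq CR^{-1/p}\Theta(r)$, with $C$ independent of $R$ and $r$. Choose $R$ with $CR^{-1/p}\leq1/2$ and iterate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, {\upshape(iii)$\Rightarrow$(ii)$\Rightarrow$(i)}]
Fix $o\in\Omega$. For $m\in\Lambda$ and integers $j\geq0$, put
$$S_m=\{x:(o|x)_m\leq\delta+1\},\qquad S_{m,j}=\{x\in S_m:j\leq d(x,m)<j+1\}.$$
The sets $S_m$ play the role of Carleson tents.

Given $x$ and $y$, some point of $[x,y]$ lies within $\delta$ of both $[o,x]$ and $[o,y]$, by connectedness. If $m\in\Lambda$ is within $1$ of this point, then $x,y\in S_m$. So Theorem \ref{ancona} and \eqref{basic} give
\begin{equation}\label{domination}
|K(x,y)|\lesssim\sum_{m\in\Lambda}(\one_{S_m}\Phi_m)(x)\,(\one_{S_m}\Phi_m)(y).
\end{equation}

If $x\in S_{m,j}$, then $m$ is within a bounded distance of a point of $[o,x]$ whose distance from $x$ is $j+O(1)$. For fixed $x$ and $j$, this confines $m$ to a ball of bounded radius. Hence $\sum_m\one_{S_{m,j}}\lesssim1$ uniformly in $j$.

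Let $f\in X$ and $h\in X'$ be nonnegative, and put
$$f_m=\frac1{a'(m)}\int_{S_m}f\Phi_m\,d\mu,\qquad h_m=\frac1{a(m)}\int_{S_m}h\Phi_m\,d\mu.$$
Proposition \ref{improve} gives $f_m\lesssim\sum_je^{-cj}\|\one_{S_{m,j}}f\|_X$. By Minkowski's inequality and the bounded overlap, $\|(f_m)\|_{\ell^p}\lesssim\|f\|_X$. In the same way $\|(h_m)\|_{\ell^{p'}}\lesssim\|h\|_{X'}$. Now \eqref{domination} yields
$$\int_\Omega(\PP^+f)\,h\,d\mu\lesssim\sum_{m\in\Lambda}a(m)a'(m)f_mh_m\lesssim\|f\|_X\|h\|_{X'}.$$
This is (ii), and (i) follows from $|\PP f|\leq\PP^+|f|$.
\end{proof}

\section{The Necessity of the $\KK_p$ Condition}

Necessity is a local matter. We keep the notation $X$ and $X'$.

\begin{proof}[Proof of Theorem \ref{main}, {\upshape(i)$\Rightarrow$(iii)}]
Suppose that $\PP$ is bounded on $X$ with norm $M$. By self-adjointness it is bounded on $X'$ with the same norm. Fix $z$, and put $b_z=\one_{B(z,r_0)}K^{1/2}$. If $f\in L^2\cap X$ is nonnegative and supported in $B(z,r_0)$, Lemma \ref{local}(c) gives
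$$|\PP(\overline{\omega_z}f)|\geq\tfrac12\,b_z\int_\Omega b_zf\,d\mu .$$
Taking the norm in $X$, and then the supremum over such $f$ with $\|f\|_X\leq1$, we obtain
\begin{equation}\label{localAp}
\|b_z\|_X\|b_z\|_{X'}\leq2M.
\end{equation}

Now let $s=r_0/A$ and $f_z=\mu(s\BB)^{-1}(\one_{s\BB}/J_z)\circ\Psi_z^{-1}$, extended by zero. The mean value property gives $\langle F,f_z\rangle=F(z)J_z(0)$ for $F\in A^2(\Omega)$. Thus $\PP f_z=\overline{J_z(0)}K_z$. By Lemma \ref{local}(a), we have $|\PP f_z|\approx|k_z|$ and $|f_z|\lesssim b_z$. Therefore
$$\|k_z\|_X\|k_z\|_{X'}\lesssim M^2\|b_z\|_X\|b_z\|_{X'}\lesssim M^3.\qedhere$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{range}]
Since $[1]_{\KK_2}=1$, the operator $\PP^+$ is bounded on $L^2$. The set of exponents in question is an interval containing $2$, by interpolation. Let $p$ belong to it, and put $\alpha=\frac12-\frac1p$.

Every real power of $|J_z|$ is subharmonic. So for $w,w'$ in a ball of small fixed radius about $z$, Lemma \ref{local}(a) gives $K(w)^\alpha\lesssim\|b_z\|_{L^p}$ and $K(w')^{-\alpha}\lesssim\|b_z\|_{L^{p'}}$. If $p\neq2$, then \eqref{localAp} implies \eqref{harnack}.

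Conversely, assume \eqref{harnack}. We show that $p$ is an interior point of the interval. Lemma \ref{local}(c) gives $a\gtrsim K^\alpha$ and $a'\gtrsim K^{-\alpha}$. Since $aa'\lesssim1$, both are equivalences. Fix $z$, and put
$$G(w)=|\langle k_z,k_w\rangle|\,(K(w)/K(z))^\alpha .$$
Then $G\lesssim1$, because $|\langle k_z,k_w\rangle|\leq a(z)a'(w)$. On the shell $V_j=\{j\leq d(z,\cdot)<j+1\}$, Proposition \ref{improve} and \eqref{basic} give $\int_{V_j}G^p\,d\nu\lesssim e^{-cj}$. Since $\nu(V_j)\lesssim e^{Cj}$, it follows that $\int_{V_j}G^q\,d\nu\lesssim e^{-cj/2}$ for all $q$ close to $p$. By \eqref{harnack},
$$\frac{\|k_z\|_{L^q}^q}{K(z)^{q/2-1}}=\int_\Omega G(w)^q\left(\frac{K(w)}{K(z)}\right)^{q/p-1}d\nu(w)\lesssim\sum_{j\geq0}e^{-cj/2}e^{C|q-p|j}\lesssim1$$
for $q$ close enough to $p$. The same argument applies to $p'$ and $q'$. Thus $1\in\KK_q$, and Theorem \ref{main} applies.
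\end{proof}

The proof of necessity in \cite{HWW} required a lower bound for the kernel. Although Theorem \ref{ancona} is an upper bound, it supplies an averaged lower bound that serves the same purpose.

\begin{proof}[Proof of Corollary \ref{simple}]
Sufficiency is \cite[Theorem 1.2]{HWW}. For necessity, let $g$ be the Bergman metric, and call the Euclidean distance to $b\Omega$ the \emph{depth}. The estimates of Catlin and McNeal for the Bergman metric and the diagonal kernel \cite{Ca89,Mc94,Mc01} give the following facts (see also \cite{Wa,LPW}).
\begin{enumerate}[(a)]
\item Condition \eqref{harnack} holds, and the inner normal segments down to a small fixed depth are quasi-geodesics with uniform constants.
\item Let $T$ be a ball of small radius $R$ in McNeal's quasi-metric that touches $b\Omega$, so that its points have depth at most $C_0R$. For $x\in T$, let $x^*$ be the point of depth $C_0R$ on the normal through $x$. Then $K(x^*)\approx\mu(T)^{-1}$ and $d(x^*,y^*)\lesssim1$ for $x,y\in T$.
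\end{enumerate}
Moreover, $\Omega$ satisfies Condition R \cite{Ca87}. So each $K_w$ is smooth on $\overline\Omega$, and the span of these kernels is dense in the space of holomorphic functions smooth on $\overline\Omega$ \cite{BL}. Approximating the constant function $1$ uniformly, we find points $w_1,\dots,w_l$ with
\begin{equation}\label{nonvanishing}
\max_i|K(x,w_i)|\gtrsim1\qquad(x\in\Omega).
\end{equation}

Suppose that $\PP$ is bounded on $L^p_\sigma$, so that $\sigma\in\KK_p$. Then each $K_{w_i}$ lies in $X\cap X'$. By \eqref{nonvanishing}, both $\sigma$ and $\sigma'$ are integrable. It is therefore enough to check the $\mathcal{B}_p$ condition on small balls $T$ as in (b).

Fix $y\in T$ and put $m=y^*$. For $x\in T$, follow the normal from $x$ to the fixed depth in (a), and continue to $w_i$ along a path of bounded length. This is a uniform quasi-geodesic through $x^*$. By (b) and the stability of quasi-geodesics \cite{BH}, the point $m$ is within a bounded distance of $[x,w_i]$.

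Since $K_{w_i}$ is bounded, \eqref{harnack} gives $\Phi_m(w_i)\lesssim K(m)^{-1/2}$ when $N$ is large. Theorem \ref{ancona} and \eqref{nonvanishing} now yield
$$\Phi_m(x)\gtrsim K(m)^{1/2}\approx\mu(T)^{-1/2}\qquad(x\in T).$$
Combining this with \eqref{norms}, we obtain
$$\left(\int_T\sigma\,d\mu\right)^{1/p}\left(\int_T\sigma'\,d\mu\right)^{1/p'}\lesssim\mu(T)\,\|\Phi_m\|_X\|\Phi_m\|_{X'}\lesssim\mu(T),$$
which is the $\mathcal{B}_p$ condition.
\end{proof}

\section{Concluding Remarks}

On an admissible domain, the weighted theory of the Bergman projection reduces to the norms of single kernels, and cancellation plays no part in it. Theorem \ref{main} does not cover all pseudoconvex domains of finite type, since Gromov hyperbolicity can fail even for a real-analytic boundary \cite{Ed}. We do not know whether the $\KK_p$ condition characterizes boundedness on all such domains. We have also not checked admissibility for the decoupled domains treated in \cite{HWW}. Finally, the parameter $N$ in our proof depends on the weight, and we have not determined the sharp dependence of the norm of $\PP$ on $[\sigma]_{\KK_p}$.

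\begin{thebibliography}{99}
\bibitem{An} A. Ancona, Negatively curved manifolds, elliptic operators, and the Martin boundary, \emph{Ann. of Math.} 125 (1987), 495--536.
\bibitem{BaBo} Z. M. Balogh and M. Bonk, Gromov hyperbolicity and the Kobayashi metric on strictly pseudoconvex domains, \emph{Comment. Math. Helv.} 75 (2000), 504--533.
\bibitem{Bek} D. B\'ekoll\'e, In\'egalit\'es \`a poids pour le projecteur de Bergman dans la boule unit\'e de $\mathbb{C}^n$, \emph{Studia Math.} 71 (1982), 305--323.
\bibitem{BB} D. B\'ekoll\'e and A. Bonami, In\'egalit\'es \`a poids pour le noyau de Bergman, \emph{C. R. Acad. Sci. Paris} 286 (1978), 775--778.
\bibitem{BL} S. Bell and E. Ligocka, A simplification and extension of Fefferman's theorem on biholomorphic mappings, \emph{Invent. Math.} 57 (1980), 283--289.
\bibitem{BDS} F. Berger, G. M. Dall'Ara and D. N. Son, Exponential decay of Bergman kernels on complete Hermitian manifolds with Ricci curvature bounded from below, arXiv:1804.07540.
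\bibitem{Ber} B. Berndtsson, The extension theorem of Ohsawa--Takegoshi and the theorem of Donnelly--Fefferman, \emph{Ann. Inst. Fourier} 46 (1996), 1083--1094.
\bibitem{Bl93} Z. B\l ocki, Estimates for the complex Monge--Amp\`ere operator, \emph{Bull. Polish Acad. Sci. Math.} 41 (1993), 151--157.
\bibitem{Bl05} Z. B\l ocki, The Bergman metric and the pluricomplex Green function, \emph{Trans. Amer. Math. Soc.} 357 (2005), 2613--2625.
\bibitem{BH} M. R. Bridson and A. Haefliger, \emph{Metric Spaces of Non-Positive Curvature}, Springer, 1999.
\bibitem{Ca87} D. Catlin, Subelliptic estimates for the $\db$-Neumann problem on pseudoconvex domains, \emph{Ann. of Math.} 126 (1987), 131--191.
\bibitem{Ca89} D. Catlin, Estimates of invariant metrics on pseudoconvex domains of dimension two, \emph{Math. Z.} 200 (1989), 429--466.
\bibitem{CT} J. M. Combes and L. Thomas, Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators, \emph{Comm. Math. Phys.} 34 (1973), 251--270.
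\bibitem{Da} R. Datko, Extending a theorem of A. M. Liapunov to Hilbert space, \emph{J. Math. Anal. Appl.} 32 (1970), 610--616.
\bibitem{DF} H. Donnelly and C. Fefferman, $L^2$-cohomology and index theorem for the Bergman metric, \emph{Ann. of Math.} 118 (1983), 593--618.
\bibitem{Ed} A. Edigarian, Non-comparable invariant metrics and failure of Gromov hyperbolicity on a real-analytic pseudoconvex domain, arXiv:2610.36124.
\bibitem{Fi} M. Fiacchi, Gromov hyperbolicity of pseudoconvex finite type domains in $\mathbb{C}^2$, \emph{Math. Ann.} 382 (2022), 37--68.
\bibitem{GHK} C. Gan, B. Hu and I. Khan, Dyadic decomposition of convex domains of finite type and applications, \emph{Math. Z.} 301 (2022).
\bibitem{GW} A. W. Green and N. A. Wagner, Weighted estimates for the Bergman projection on planar domains, arXiv:2309.15754.
\bibitem{He} G. Herbort, The pluricomplex Green function on pseudoconvex domains with a smooth boundary, \emph{Internat. J. Math.} 11 (2000), 509--522.
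\bibitem{Ho} L. H\"ormander, \emph{An Introduction to Complex Analysis in Several Variables}, 3rd ed., North-Holland, 1990.
\bibitem{HWW} Z. Huo, N. A. Wagner and B. D. Wick, A B\'ekoll\`e--Bonami class of weights for certain pseudoconvex domains, arXiv:2001.08302.
\bibitem{HWW2} Z. Huo, N. A. Wagner and B. D. Wick, Bekoll\'e--Bonami estimates on some pseudoconvex domains, arXiv:2001.07868.
\bibitem{Kl} M. Klimek, \emph{Pluripotential Theory}, Oxford University Press, 1991.
\bibitem{LS} L. Lanzani and E. M. Stein, The Bergman projection in $L^p$ for domains with minimal smoothness, \emph{Illinois J. Math.} 56 (2012), 127--154.
\bibitem{LPW} H. Li, X. Pu and L. Wang, The Kobayashi metric and Gromov hyperbolicity on pseudoconvex domains of finite type in $\mathbb{C}^2$, arXiv:2306.12140.
\bibitem{Mc94} J. D. McNeal, Estimates on the Bergman kernels of convex domains, \emph{Adv. Math.} 109 (1994), 108--139.
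\bibitem{Mc01} J. D. McNeal, Invariant metric estimates for $\db$ on some pseudoconvex domains, \emph{Ark. Mat.} 39 (2001), 121--136.
\bibitem{Va} J. V\"ais\"al\"a, Gromov hyperbolic spaces, \emph{Expo. Math.} 23 (2005), 187--231.
\bibitem{WW} N. A. Wagner and B. D. Wick, Weighted $L^p$ estimates for the Bergman and Szeg\H{o} projections on strongly pseudoconvex domains with near minimal smoothness, arXiv:2004.10248.
\bibitem{Wa} H. Wang, Estimates of the Kobayashi metric and Gromov hyperbolicity on convex domains of finite type, arXiv:2211.10662.
\bibitem{Z16} A. Zimmer, Gromov hyperbolicity and the Kobayashi metric on convex domains of finite type, \emph{Math. Ann.} 365 (2016), 1425--1498.
\bibitem{Z17} A. Zimmer, Gromov hyperbolicity, the Kobayashi metric, and $\mathbb{C}$-convex sets, \emph{Trans. Amer. Math. Soc.} 369 (2017), 8437--8456.
\bibitem{Z21} A. Zimmer, Compactness of the $\db$-Neumann problem on domains with bounded intrinsic geometry, \emph{J. Funct. Anal.} 281 (2021), 108992.
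\end{thebibliography}

\end{document}
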